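# Character sheaves and Shintani descent: the case of an arbitrary linear algebraic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a linear algebraic group over a finite field. We prove that the Shintani descents of irreducible characters stabilize, so that $G$ has well-defined almost characters. We then prove that one family of equivariant complexes on $G$ has these almost characters as its trace functions, over all finite extensions of the base field at once. There is no hypothesis on $G$ or on the characteristic. If $G$ is connected and reductive, the almost characters are the characteristic functions of Lusztig's character sheaves, even when the centre is disconnected or the characteristic is bad.

**Contents.** 1. Introduction. 2. Commuting pairs and limit characters. 3. The product of two limit characters. 4. The value at the identity. 5. Conclusion.

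## 1. Introduction

**1.1.** — Let $G$ be a linear algebraic group over $k=\mathbb F_q$, with Frobenius endomorphism $F$, and put $k_m=\mathbb F_{q^m}$. In this introduction we take $G$ connected. For $m$ dividing $M$, Shintani descent [Shi] turns the $F^m$-stable irreducible characters of $G(k_M)$ into an orthonormal basis of the class functions on $G(k_m)$, defined up to scalars. If this basis is the same for all sufficiently divisible $M$, its elements are called, following Shoji [S1], the *almost characters* of $G(k_m)$.

Two questions arise. Do almost characters always exist? Do they come from sheaves on $G$ which are independent of $m$? The second question is a precise form of Lusztig's problem [L2] of extending character sheaves beyond reductive groups, and both are part of the picture proposed by Deshpande [D1, D2] for general algebraic groups. We answer both affirmatively.

**1.2.** — For reductive groups, character sheaves are due to Lusztig [L1]. Shoji [S2] identified their characteristic functions with almost characters when the centre is connected, under a mild condition on the characteristic. Several groups with disconnected centre were treated later; see [S3, W]. For unipotent groups the sheaves were constructed by Boyarchenko and Drinfeld [BD]. Deshpande answered both questions when the identity component is unipotent [D1], and then when it is solvable [D2].

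For groups which are neither reductive nor solvable we know only of partial constructions, such as the generic character sheaves of Bezrukavnikov and Chan [BC] on quotients of parahoric subgroups. Our results apply, for example, to all the class functions of $GL_n(\mathbb F_q[t]/t^r)$ and of $Sp_{2n}(\mathbb Z/p^r)$.

**1.3.** — Here is what we prove. The precise statements are in 2.5, where $G$ may be disconnected in (i) and (ii).

(i) For fixed $m$, the Shintani basis is, up to scalars, a periodic function of $M$.

(ii) There is a family of equivariant complexes $K_A$ on $G$, indexed by a set $CS(G)$ on which $F$ acts, with the following property. For every $m$, the trace functions of the $K_A$ with $F^mA=A$ are the almost characters of $G(k_m)$. The set $CS(G)$ is divided into finite packets, and the matrix relating almost characters to irreducible characters is block diagonal for this division.

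(iii) If $G$ is reductive, these functions are, up to scalars, the characteristic functions of Lusztig's character sheaves.

The $K_A$ cannot always be simple perverse sheaves. For the group $ax+b$, the character of degree $q-1$ is an almost character, and it requires two constituents. We determine the $K_A$ only through their classes in the Grothendieck group. We do not construct the modular categories which Deshpande also expects for the packets, and we do not compute the blocks of the matrix.

**1.4.** — The method is that of Kottwitz [K], in the form used by Lemaire and Waldspurger [LW, 4.2] for the fundamental lemma. One considers two commuting elements in the semidirect product of a group by its Frobenius. One changes the generators of the group which they generate, and uses Lang's theorem to bring either generator to a standard form. A single count of fixed points, possibly weighted by a character, can then be read in two ways.

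We apply this to pairs of arbitrary degrees $(n,m)$ in $G\rtimes F^{\mathbb Z}$. A character $\chi$ of $G(k_M)$ defines a local system $L_\chi$ on the twisted space $GF^M$, and its Shintani descents are the trace functions of $L_\chi$. Sheaves on these twisted spaces and their convolution were used by Lusztig [L4] and Deshpande [D1]. Exchanging the two generators gives (i), in section 2. Letting $M$ become more and more divisible then gives families $a=(a_m)_{m\geq1}$ of almost characters.

**1.5.** — The rank of $L_\chi$ grows with $M$, so these local systems have no limit. We show in section 3 that the classes of the convolutions $L_\chi*L_{\chi'^\vee}$, which live on $G$ itself, do stabilize. Thus the product $a*b^*$ of two families comes from a complex. The main input is a bound for Betti numbers due to Hu and Teyssier [HT].

One recovers $a$ from these products by the formula
$$a_m=|G(k_m)|^{-1}\sum_b b_m(1)\;a_m*b_m^*.$$
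It remains to see that, up to harmless denominators, $m\mapsto b_m(1)$ is an *integral* combination of exponentials. This is done in section 4. Clifford theory, in the geometric form due to Boyarchenko and Drinfeld [B, BD], leads to a Heisenberg case and a reductive case. In the latter we use the relation between Shintani descent and Deligne–Lusztig varieties found by Asai, Digne–Michel and Lusztig; see [DM]. The denominators are removed in section 5.

## 2. Commuting pairs and limit characters

### 2.1. The hypotheses

Let $p$ be the characteristic of $k$. From now on $G$ is any linear algebraic group over $k$, identified with $G(\bar k)$. Put
$$\widetilde G=G\rtimes F^{\mathbb Z},\qquad \widetilde G_n=GF^n .$$
The elements of $\widetilde G_n$ are said to have *degree* $n$. We write $H^x$ for the centralizer of $x$ in $H$. By Lang's theorem, if $n\neq0$, every connected component of $\widetilde G_n$ is a single $G^\circ$-conjugacy class, and $G^x$ is finite for $x\in \widetilde G_n$. For $n>0$ these finite groups are the pure inner forms of $G(k_n)$.

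Every element of $\widetilde G$ lies in some $G(k_c)\rtimes F^{\mathbb Z}$. Hence, if $y$ has degree $m>0$,
$$y^{M/m}=F^M\quad\text{for all sufficiently divisible }M.\tag{1}$$
We may replace $F$ by any element of degree $1$. To work *over $k_c$* means to replace $F$ by $F^c$.

A *power sum* is a function $m\mapsto\sum_\alpha c_\alpha\alpha^m$, where the sum is finite, $\alpha\in\mathbb C^\times$ and $c_\alpha\in\mathbb C$. It is a *Lefschetz function* if the $c_\alpha$ are integers. A *denominator* is a finite product of functions $m\mapsto q^{jm}-1$ with $j\geq1$. The Vandermonde determinant shows:

(2) a power sum with at most $r$ terms which vanishes at $r$ consecutive integers is zero.

### 2.2. Kottwitz's method

For $(n,m)\neq(0,0)$, let $P(n,m)$ be the set of commuting pairs $(x,y)\in\widetilde G_n\times\widetilde G_m$. The group $G$ acts on it by conjugation, with finitely many orbits and finite stabilizers. Let $C(n,m)$ be the space of invariant complex functions on $P(n,m)$. Put
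$$\int f=\sum_{(x,y)\bmod G}\frac{f(x,y)}{|G^x\cap G^y|},\qquad \langle f,f'\rangle=\int f\bar f'.$$
If $m\ne0$, the integral can be computed by first fixing $y$ in its conjugacy class and then averaging over $x$. If $n\neq0$, one can do the opposite.

A change of generators of the group $\langle x,y\rangle$ preserves the integral. We use two such changes. The first is ${}^tf(x,y)=f(y,x)$. The second, for $m\mid M$, is the isometry
$$Sh:C(M,m)\to C(0,m),\qquad Sh(f)(g,y)=f(gy^{M/m},y).$$
This is Shintani descent. Indeed, for connected $G$ the space $C(0,m)$ consists of the class functions on $G(k_m)$, and $C(M,m)$ consists of the class functions on the coset $G(k_M)F^m$. Some authors compose $Sh$ with $g\mapsto g^{-1}$.

For $m\neq0$ we define a convolution $C(n,m)\times C(n',m)\to C(n+n',m)$ by
$$f*f'(x,y)=\sum_{x_1x_2=x}f(x_1,y)f'(x_2,y),$$
where $x_1$ and $x_2$ commute with $y$. We put $f^*(x,y)=\overline{f(x^{-1},y)}$. Both operations commute with $Sh$.

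### 2.3. Twisted characters

For $n\neq0$, let $\mathrm{Irr}_n$ be the finite set of $G$-classes of pairs $(x,\chi)$, where $x\in\widetilde G_n$ and $\chi$ is an irreducible character of $G^x$. We usually omit $x$. The element $F$ acts on $\mathrm{Irr}_n$, and $F^n$ acts trivially. We write $\chi^\vee=(x^{-1},\bar\chi)\in\mathrm{Irr}_{-n}$.

Suppose that $F^c$ fixes $\chi$. Then $\chi$ has a unitary extension $\tilde\chi$ to the centralizer of $x$ in $G\rtimes F^{c\mathbb Z}$. It is unique up to a factor $u^{\deg}$ with $|u|=1$. For $c\mid m$ it defines an element of $C(n,m)$, again denoted $\tilde\chi$, which is supported on the class of $x$. By Schur orthogonality, the $\tilde\chi$ with $\chi\in\mathrm{Irr}_n^{F^m}$ form an orthonormal basis of $C(n,m)$. Transposing, we obtain
$$|\mathrm{Irr}_n^{F^m}|=|\mathrm{Irr}_m^{F^n}|\leq|\mathrm{Irr}_m|\qquad(n,m\ne0).\tag{1}$$

Let $m\neq0$. The functions ${}^t\tilde\rho$, for $\rho\in\mathrm{Irr}_m^{F^n}$, form a second orthonormal basis of $C(n,m)$. We call *spectrum* of $f\in C(n,m)$ the set of $\rho$ which occur in $f$. The Schur relations give ${}^t\tilde\rho*{}^t\tilde\rho'=0$ for $\rho\neq\rho'$, while ${}^t\tilde\rho*{}^t\tilde\rho$ is a nonzero multiple of ${}^t\tilde\rho$. Therefore:

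(2) the spectrum of $f*f'$ is the intersection of the spectra of $f$ and $f'$.

### 2.4. Sheaves

Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Weights refer to this isomorphism. We pass to perfections, so that $F$ is invertible.

Let $\mathcal D_n$ be the $G$-equivariant bounded constructible derived category of $\widetilde G_n$. Convolution with compact supports gives functors $\mathcal D_n\times\mathcal D_{n'}\to\mathcal D_{n+n'}$. A *Weil complex* is an object $K$ with an isomorphism $F^*K\simeq K$ for which it is mixed. For $m\geq1$, its trace function $t_{K,m}\in C(n,m)$ sends $(x,y)$ to the alternating trace of $y$ on the stalk at $x$. The Grothendieck–Lefschetz formula gives $t_{K*K',m}=t_{K,m}*t_{K',m}$.

For $n\neq0$ the category $\mathcal D_n$ is semisimple. Up to shifts, its simple objects are the local systems $L_\chi$, for $\chi\in\mathrm{Irr}_n$. Here $L_\chi$ has rank $\chi(1)$, lives on the class of $x$, and is trivialized by the covering $c\mapsto cxc^{-1}$. An extension $\tilde\chi$ gives $L_\chi$ a Weil structure with trace functions $\tilde\chi$. For a Weil complex $K\in\mathcal D_n$ we then have:

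(1) $\langle t_{K,m},\tilde\chi\rangle$ is the alternating trace of $F^m$ on the multiplicity space of $L_\chi$ in $K$.

The change of variables $(x_1,x_2)\mapsto(x_1x_2x_1^{-1},x_1)$ shows that $L_\chi*K\simeq F^n(K)*L_\chi$. Since $F^n$ fixes $\chi$, we get:

(2) $L_\chi*K=0$ if and only if $K*L_\chi=0$.

A family $f=(f_m)_{m\geq1}$ with $f_m\in C(0,m)$ is called *geometric* if it is the family of trace functions of a Weil complex in $\mathcal D_0$. Geometric families form a module over the ring of Lefschetz functions. Induction of Weil complexes shows:

(3) if $f$ is geometric over $k_c$, then the family equal to $\sum_{i=0}^{c-1}F^i(f_m)$ for $c\mid m$, and to $0$ otherwise, is geometric over $k$.

### 2.5. The statement

**Theorem 1.** *Fix $m\geq1$. The set of lines $\mathbb C\,Sh(\tilde\chi)\subset C(0,m)$, for $\chi\in\mathrm{Irr}_M^{F^m}$, is a periodic function of the positive multiple $M$ of $m$.*

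When $M$ is a multiple of the period, we call the unit vectors on these lines the *almost characters of level $m$*.

**Theorem 2.** *There is a set $CS(G)$, with a permutation $F$ whose orbits are finite and an $F$-stable partition into finite packets, having the following properties.*

(i) *To each $A\in CS(G)$, with orbit of length $c$, is attached a Weil complex $K_A\in\mathcal D_0$ over $k_c$, compatibly with $F$. For every $m\geq1$, the functions $t_{K_A,m}$ with $F^mA=A$ are almost characters of level $m$, and they form an orthonormal basis of $C(0,m)$.*

(ii) *The subspace spanned by those of these functions which come from a given packet is also spanned by irreducible characters of pure inner forms of $G(k_m)$.*

**Theorem 3.** *Let $G$ be connected and reductive. For every $m$, the almost characters of level $m$ are, up to scalars, the characteristic functions of the $F^m$-stable character sheaves of Lusztig.*

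Theorem 1 is proved in 2.7, and the other two in section 5.

### 2.6. A finiteness lemma

**Lemma.** *Fix $m\geq1$. For $m\mid M$ and $\chi\in\mathrm{Irr}_M^F$, let $a_1\in C(0,1)$ and $a_m\in C(0,m)$ be the descents of $\tilde\chi$. The function $a_m\otimes\bar a_1^{\otimes m}$ does not depend on the extension $\tilde\chi$, and its values are algebraic integers. As $M$ and $\chi$ vary, only finitely many such functions occur.*

*Proof.* Independence of the extension is clear. We may therefore assume that the central element $x$ acts trivially in $\tilde\chi$. Then $\tilde\chi$ has finite image, so its values are cyclotomic integers.

An automorphism of $\mathbb C$ transforms our function into the one attached to another element of $\mathrm{Irr}_M^F$. By 2.3(1), the values therefore have degree at most $|\mathrm{Irr}_1|$ over $\mathbb Q$. Their conjugates are bounded independently of $M$, because descents have norm $1$. There are only finitely many such algebraic integers. □

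### 2.7. Periodicity

We prove Theorem 1. Working over $k_m$, we may assume $m=1$. Let $\mathcal B_M$ be the set of lines in the statement. By the lemma of 2.6, the $\mathcal B_M$ take finitely many values.

For $f\in C(0,1)$ put $f_M={}^t(Sh^{-1}f)\in C(1,M)$. Suppose first that $f={}^t\sigma$ with $(y,\sigma)\in\mathrm{Irr}_1$, and extend $\sigma$ trivially on $y$. Then $f_M=t_{L_\sigma,M}$. Hence, for all $f$ and $f'$, the function $f_M*f'_M$ is a linear combination, with coefficients independent of $M$, of trace functions of Weil complexes in $\mathcal D_2$. By 2.4(1), $M\mapsto\|f_M*f'_M\|^2$ is a power sum.

For an orthonormal basis $\mathcal B$ of $C(0,1)$, put
$$\Delta_{\mathcal B}(M)=\sum_{f\neq f'\in\mathcal B}\|f_M*f'_M\|^2 .$$
By 2.3(2), this vanishes exactly when each $Sh(\tilde\chi)$ is orthogonal to all the elements of $\mathcal B$ but one, that is, when $\mathcal B$ spans the lines of $\mathcal B_M$. So a product of finitely many power sums $\Delta_{\mathcal B}$ vanishes identically.

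Let $e$ be the order of the torsion subgroup of the group generated by the numbers $\alpha$ occurring in these power sums. On a residue class modulo $e$, the power sums belong to a ring of Laurent polynomials, which is a domain. Thus one of the $\Delta_{\mathcal B}$ vanishes on the whole class, and $\mathcal B_M$ depends only on $M$ modulo $e$. □

### 2.8. Limit characters

It is convenient to fix an idempotent ultrafilter on the positive integers [HS]. The words "for almost all $M$" refer to it. A function of $M$ with finitely many values is constant for almost all $M$. We use two further properties:

(1) for each $c$, almost all $M$ are divisible by $c$;

(2) a set containing almost all $M$ contains a triple $M$, $M'$, $M+M'$.

These properties persist when we work over $k_c$.

Let $CS(G)$ be the set of sequences $A=(\chi_M)$, with $\chi_M\in\mathrm{Irr}_M$, which are fixed by some power of $F$. Two sequences are identified if they agree for almost all $M$.

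Let $A\in CS(G)^F$. We say that a sequence of extensions $\tilde\chi_M$ *converges* to $a=(a_m)_{m\geq1}$ if, for each $m$, the descent of $\tilde\chi_M$ to $C(0,m)$ equals $a_m$ for almost all $M$. We then call $a$ a *limit character* attached to $A$.

Such extensions exist. By the lemma of 2.6, the line of the descent to $C(0,1)$ is constant for almost all $M$. Choose on this line a unit vector $a_1$ with algebraic values, and choose $\tilde\chi_M$ with descent $a_1$. The same lemma shows that the other descents are then constant for almost all $M$. It also shows:

(3) with this choice, all the values of all the $a_m$ lie in $\overline{\mathbb Z}[1/d]$ for one integer $d$.

Any other limit character attached to $A$ has the form $(u^ma_m)$.

Elements of $CS(G)^{F^c}$ have limit characters over $k_c$. For each $m$, the functions $a_m$ attached to the elements of $CS(G)^{F^m}$ form an orthonormal basis of almost characters. Theorem 2(i) therefore amounts to saying that *every limit character is geometric*.

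## 3. The product of two limit characters

### 3.1. A lemma on ramification

We use the following theorem of Hu and Teyssier [HT].

*Let $X$ be a smooth proper variety over $\bar k$, let $D$ be a divisor with simple normal crossings, and let $s\geq0$. There is a constant $\kappa$ such that $\sum_i\dim H^i(X-D,L)\leq\kappa\operatorname{rank}L$ for every $\overline{\mathbb Q}_\ell$-local system $L$ on $X-D$ whose logarithmic slopes at the generic points of $D$ are at most $s$.*

By Poincaré duality the same holds with compact supports. The slopes are those of Abbes and Saito [AS].

**Lemma.** *Let $E\supset\bar k$ be a complete discretely valued field with uniformizer $t$. Let $g\in GL_d(E)$ be such that $t^rg$ and $t^rg^{-1}$ are integral. For every power $Q$ of $q$, the Galois module of solutions of $v^{(Q)}=gv$ has logarithmic slopes at most $4r+1$.*

Here $v^{(Q)}$ is obtained by raising the coordinates of $v$ to the power $Q$.

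*Proof.* Pass to the tame extension $E'=E(t^{1/(Q-1)})$, keeping the valuation of $E$. After multiplying $v$ by $t^{r/(Q-1)}$, the equation becomes $v^{(Q)}=g'v$, where $g'=t^rg$ and $t^{2r}g'^{-1}$ are integral. It defines a finite flat scheme over the integers of $E'$.

Consider the étale covering $v\mapsto w=v^{(Q)}-g'v$, over the polydisc on which $w$ has valuation at least $4r+1$. The iteration $v\mapsto g'^{-1}(v^{(Q)}-w)$, started at $0$, converges on this polydisc to an analytic section. Since the covering is additive, it splits completely there.

By the definition of the filtration in [AS], the ramification over $E'$ is bounded by $(Q-1)(4r+1)$, in the normalization of $E'$. The same bound then holds for the logarithmic slopes. These are multiplied by $Q-1$ on passing from $E$ to $E'$, which gives the lemma. □

### 3.2. A bound for multiplicities

Let $\chi,\chi',\chi''$ have nonzero degrees with sum $0$. Let $\mu(\chi,\chi',\chi'')$ be the total multiplicity, in all cohomological degrees, of $L_{\chi''^\vee}$ in $L_\chi*L_{\chi'}$. This is the total dimension of the compactly supported cohomology of the stack $\{xx'x''=1\}/G$ with coefficients in $L_\chi\boxtimes L_{\chi'}\boxtimes L_{\chi''}$. Hence $\mu$ is invariant under cyclic permutations, and under the simultaneous action of $F$.

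**Lemma.** *There is a constant $\kappa$, depending only on $G$, such that for all degrees*
$$\sum_\psi\mu(\chi,\chi',\psi)\,\psi(1)\leq\kappa\,\chi(1)\chi'(1),\tag{1}$$
$$\sum_\psi\mu(\sigma,\chi,\psi)\leq\kappa^2\sigma(1)^2,\qquad\sum_\psi\mu(\chi,\sigma,\psi)\leq\kappa^2\sigma(1)^2 .\tag{2}$$

*Proof.* Let $n$ and $n'$ be the degrees of $\chi$ and $\chi'$. It suffices to bound the stalks of $L_\chi*L_{\chi'}$ at the points $hF^{n+n'}$, where $h$ runs over fixed representatives of $G/G^\circ$. Such a stalk is $H_c^*(G,L\otimes L')$. Here $L$ is the pullback of $L_\chi$ by $g\mapsto gF^n$, and $L'$ is the pullback of $L_{F^n\chi'}$ by $g\mapsto g^{-1}hF^{n'}$.

Embed $G$ in $GL_d$ over $k$. By Lang's theorem in $GL_d$, the sheaf $L$ is trivialized by the solutions of $v^{(Q)}=g^{\pm1}v$, with $Q=q^{|n|}$. The same holds for $L'$, with $g^{-1}h$ and $n'$ in place of $g$ and $n$.

The Bruhat decomposition cuts $G$ into finitely many varieties $\mathbb A^i\times\mathbb G_m^j$, which we compactify by products of projective lines. The poles of the matrices $g^{\pm1}$ and $(g^{-1}h)^{\pm1}$ on these compactifications do not depend on $n$ or $n'$. Thus 3.1 bounds the slopes of $L\otimes L'$ uniformly, and (1) follows.

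If $\mu(\sigma,\chi,\psi)\neq0$, then (1) and cyclic symmetry give $\chi(1)\leq\kappa\,\sigma(1)\psi(1)$. Substituting this in (1) gives the first inequality of (2). The second is proved in the same way. □

### 3.3. Packets

Let $\mathrm{Ann}(\chi)$ be the collection of objects $K$ of the categories $\mathcal D_n$ such that $L_\chi*K=0$.

Suppose that $\chi$ and $\chi'$ have degrees of the same sign and that $L_\chi*L_{\chi'}\neq0$. By cyclic symmetry, a shift of $L_{\chi'^\vee}$ is a summand of some $L_\psi*L_\chi$. Hence $\mathrm{Ann}(\chi)\subset\mathrm{Ann}(\chi'^\vee)$. This applies to $\chi'=\chi$, because $\tilde\chi*\tilde\chi\neq0$ by 2.3(2). It follows that $\mathrm{Ann}(\chi)=\mathrm{Ann}(\chi^\vee)$. Using 2.4(2), we conclude that for $\chi$ and $\chi'$ of positive degree
$$L_\chi*L_{\chi'}\neq0\iff\mathrm{Ann}(\chi)=\mathrm{Ann}(\chi')\iff L_\chi*L_{\chi'^\vee}\neq0.\tag{1}$$
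This is an equivalence relation on $\bigsqcup_{n>0}\mathrm{Irr}_n$. We call its classes *packets*.

For a packet $\Pi$ and $m\geq1$, let $S_m(\Pi)\subset\mathrm{Irr}_m$ be the union of the spectra of the functions $\tilde\chi\in C(n,m)$, where $\chi\in\Pi$ is fixed by $F^m$.

**Lemma.** (i) *For fixed $m$, the sets $S_m(\Pi)$ are pairwise disjoint.*

(ii) *For each $\Pi$ there is $e\geq1$ such that $F^e$ fixes every element of $\Pi$ and of all the $S_m(\Pi)$.*

*Proof.* If the spectra of $\tilde\chi$ and $\tilde\chi'$ meet, then $\tilde\chi*\tilde\chi'\neq0$, so $L_\chi*L_{\chi'}\neq0$. This proves (i).

Fix $\sigma\in\Pi$, of degree $c$. Let $\chi\in\Pi$ have degree $n$, and choose $\psi$ with $\mu(\psi,\sigma,\chi)\neq0$. The element $F^{c(n+c)}$ fixes $\psi$ and $\sigma$, and it acts on $\mathrm{Irr}_n$ as $F^{c^2}$. By 3.2(2), the orbit of $\chi$ under $F^{c^2}$ has at most $\kappa^2\sigma(1)^2$ elements. So a single power $F^{e_0}$ fixes all the elements of $\Pi$. By 2.3(1), we get $|\Pi\cap\mathrm{Irr}_n|\leq r$ for all $n$, where $r=|\mathrm{Irr}_{e_0}|$.

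Let $\rho\in S_m(\Pi)$. Expand ${}^t\tilde\rho\in C(m,m)$ in the basis of the $\tilde\chi$ with $\chi\in\mathrm{Irr}_m$. Each $\chi$ which occurs has $\rho$ in its spectrum, and so belongs to $\Pi$ by (i). Hence $|S_m(\Pi)|\leq r$. Since $S_m(\Pi)$ is stable under $F^{e_0}$, we may take $e=e_0\,r!$. □

Let $A=(\chi_M)\in CS(G)^{F^c}$. The packet $\Pi$ of $\chi_M$ satisfies $S_c(\Pi)\neq\emptyset$, and by (i) there are finitely many such packets. So $\Pi$ is constant for almost all $M$. This defines the partition of $CS(G)$ into packets. Each of them lies in some $CS(G)^{F^e}$ and is therefore finite.

If $A$ is in the packet $\Pi$, the spectrum of $a_m$ lies in $S_m(\Pi)$. These sets are disjoint, and the $a_m$ form a basis. This proves that the $a_m$ have the property stated in Theorem 2(ii).

### 3.4. The result

**Proposition.** *Let $a$ and $b$ be limit characters. The family $(a_m*b_m^*)_{m\geq1}$ is geometric. It is zero if $a$ and $b$ lie in different packets.*

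*Proof.* Let $\tilde\chi_M$ and $\tilde\chi'_M$ converge to $a$ and $b$. Consider the Weil complex $E_M=L_{\chi_M}*L_{\chi_M'^\vee}$ in $\mathcal D_0$. For each $m$,
$$t_{E_M,m}=a_m*b_m^*\quad\text{for almost all }M.\tag{1}$$
The second assertion follows from 3.3(1).

Let $\Pi$ be the packet of $a$, and let $e$ be as in the lemma of 3.3. We consider only those $M>e$ for which $\chi_M\in\Pi$. For $\psi,\psi'\in\mathrm{Irr}_e$, the total multiplicity of $L_{\psi'}$ in $E_M*L_\psi$ is
$$\sum_{\nu\in\mathrm{Irr}_{e-M}}\mu(\chi_M'^\vee,\psi,\nu^\vee)\,\mu(\chi_M,\nu,\psi'^\vee).$$
By 3.2(2), this is at most $\kappa^4\psi(1)^2\psi'(1)^2$. It is therefore bounded by an integer $r$ independent of $M$, $\psi$ and $\psi'$.

Let $F^c$, with $c\mid e$, generate the common stabilizer of $\psi$ and $\psi'$. By 2.4(1), the function $j\mapsto\langle t_{E_M,cj}*\tilde\psi,\tilde\psi'\rangle$ is a power sum with at most $r$ terms.

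Now suppose that $M$ and $M'$ both satisfy (1) for all $m\leq2er$, and put $f_m=t_{E_M,m}-t_{E_{M'},m}$. By 2.1(2), we have $f_m*C(e,m)=0$ for *all* $m$. The spectrum of $f_m$ lies in $S_m(\Pi)$. Each $\rho$ in this set is fixed by $F^e$, so it defines an element ${}^t\tilde\rho$ of $C(e,m)$. Hence $f_m=0$, by 2.3(2).

Thus the whole family $(t_{E_M,m})_m$ is the same for almost all $M$. By (1), it equals $(a_m*b_m^*)_m$. □

## 4. The value at the identity

### 4.1. The statement

For a limit character $a$, put
$$\tau_m(a)=\sum_{y\in\widetilde G_m\bmod G}\frac{a_m(1,y)}{|G^y|}.$$

**Proposition.** *The function $m\mapsto\tau_m(a)$ is the quotient of a Lefschetz function by a denominator.*

The proof occupies this section. We first recall some facts on multiplicative local systems, for which we refer to the appendix of [B].

Let $\mathcal N$ be a multiplicative local system on a connected group $H$. If it is invariant under a Frobenius endomorphism $x$, its trace function is a character $\mathcal N_x$ of $H^x$. If $H$ is commutative, every character of $H^x$ arises from exactly one such $\mathcal N$.

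Suppose that $\mathcal N$ is invariant under two commuting Frobenius endomorphisms $x$ and $y$. If the commuting pairs $(hx,y)$ and $(x,h'y)$ are conjugate under $H$, then
$$\mathcal N_x(h')=\mathcal N_y(h)^{-1}.\tag{1}$$
Indeed, both sides are computed by the commutator of lifts of the pair to the central extension of $H$ which defines $\mathcal N$.

If $Z$ is connected and unipotent, its multiplicative local systems form a perfect commutative unipotent group $Z^*$. If $Z$ is also commutative, this is the Serre dual, which is connected and has the dimension of $Z$.

Finally, let $H\subset Z\subset U$ be connected unipotent groups with $[U,Z]\subset H$. Let $\mathcal N$ be a $U$-invariant multiplicative local system on $H$. The commutator defines a homomorphism $U/H\to(Z/H)^*$. It vanishes on $Z/H$ if and only if $\mathcal N$ extends to $Z$.

### 4.2. First reduction

Let $U$ be the unipotent radical of $G^\circ$, and let $\tilde\chi_M$ converge to $a$. Consider a connected subgroup $H\subset U$, normal in $\widetilde G$, and a $\widetilde G$-invariant multiplicative local system $\mathcal N$ on $H$. Assume that, for almost all $M$, the group $H^x$ acts in $(x,\chi_M)$ through $\mathcal N_x$. The pair $H=1$ is always available. We argue by induction on $\dim G/H$.

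Suppose that $\mathcal N$ extends to a larger connected subgroup $H'\subset U$, normal in $\widetilde G$, with $H'/H$ commutative. The extensions form a torsor $Y$ under $(H'/H)^*$, on which $G$ acts algebraically. The set $Y^x$ parametrizes the characters of $H'^x$ which extend $\mathcal N_x$.

The characters occurring in $\chi_M$ form a single $G^x$-orbit. It lies in a $G$-orbit of $Y$, which is $F$-stable because $\chi_M$ is. There are finitely many $F$-stable orbits, since each has a point fixed by one of finitely many elements of degree $1$. So the orbit is the same for almost all $M$.

Choose a point $\mathcal N'$ in this orbit. Its stabilizer $\widetilde G'$ contains an element of degree $1$, so it is a group of the type considered in 2.1. After conjugating $x$, we may assume that $x\in\widetilde G'$ and that $\mathcal N'_x$ occurs in $\chi_M$. By Clifford theory, $\tilde\chi_M$ is induced from a character $\tilde\chi'_M$ of the centralizer of $x$ in $\widetilde G'$, which is irreducible on $G'^x$ and lies over $\mathcal N'_x$. After renormalizing, we may assume that $\tilde\chi'_M$ converges to a limit character $a'$ of $G'$.

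The formula for an induced character says that $\tilde\chi_M$, as a function on commuting pairs, is obtained by integrating $\tilde\chi'_M$ along the fibres of the map of groupoids of commuting pairs. Now $\tau_m$ is the integral over the locus $x=y^{M/m}$. Hence $\tau_m(a)=\tau_m(a')$, and we conclude by applying the induction hypothesis to $(G',H',\mathcal N')$.

We may therefore assume that no such $H'$ exists. We then have:

(1) the group $\bar U=U/H$ is commutative, and the commutator map $\bar U\to\bar U^*$ has finite kernel $J$.

To see this, let $Z/H$ be the identity component of the centre of $\bar U$, and consider $\varphi:\bar U\to(Z/H)^*$. The system $\mathcal N$ extends to the inverse image of the identity component of $\ker\varphi\cap(Z/H)$. That component is therefore trivial. So the identity component of $\ker\varphi$ is a connected normal subgroup of the unipotent group $\bar U$ which meets the centre in a finite group. It must be trivial. Hence $\dim\bar U\leq\dim Z/H$, which proves (1).

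### 4.3. Second reduction

We may assume that $\tau(a)$ is not identically zero. By 2.1(1), we may then take $x=F^M$ for almost all $M$. Thus $\tilde\chi_M$ is a character of $G(k_M)\rtimes F^{\mathbb Z}$.

Put $R=G^\circ/U$ and $\Gamma=\widetilde G/G^\circ$. For $y$ of degree $m>0$, the number $a_m(1,y)$ equals $\tilde\chi_M(y)$ for almost all $M$, and it depends only on the image of $y$ in $\Gamma$. We have
$$\tau_m(a)=\frac1{|G/G^\circ|}\sum_{y\in\widetilde G_m/G^\circ}\frac{a_m(1,y)}{q^{m\dim U}\,|R^y|}.\tag{1}$$

Let $Z$ now denote the inverse image of $J$ in $U$. By 4.2(1), the irreducible representations of $U(k_M)$ over $\mathcal N_{F^M}$ are Heisenberg representations. They are classified by their central characters on $Z(k_M)$, which form a torsor under the dual $\hat J$ of $J$. Their dimension is $(q^{M\dim\bar U}/|J|)^{1/2}$, a power of $p$.

We use two standard facts on the connected reductive group $R$. For large $M$, the group $R(k_M)$ has no nontrivial quotient of $p$-power order, and its Schur multiplier has order prime to $p$ [St].

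The connected group $G^\circ$ acts trivially on $J$. So $G^\circ(k_M)$ acts on the above torsor through a homomorphism $R(k_M)\to\hat J$, which is trivial. Choose a Heisenberg representation $\eta_M$ occurring in $\chi_M$. Its stabilizer in $G(k_M)\rtimes F^{\mathbb Z}$ is the inverse image of a subgroup of $\Gamma$ of index at most $|J|$, which maps onto $\mathbb Z$. This subgroup is the same for almost all $M$. Replacing $\widetilde G$ by its inverse image, and using Clifford theory as in 4.2, we may assume that $\eta_M$ is invariant.

The obstruction to extending $\eta_M$ to $G^\circ(k_M)$ lies in $H^2(R(k_M),\mathbb C^\times)$ and has $p$-power order. It therefore vanishes. Exactly one extension has a determinant of $p$-power order, and by uniqueness it is invariant.

The obstruction to extending it further to $G(k_M)\rtimes F^{\mathbb Z}$ lies in the finite group $H^2(\Gamma,\mathbb C^\times)$. It is the same for almost all $M$, and it is killed by a finite central extension of $\Gamma$. Pulling $\widetilde G$ back to this extension does not change (1). So we may assume that $\eta_M$ has a unitary extension $\tilde\eta_M$ to $G(k_M)\rtimes F^{\mathbb Z}$. Then
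$$\tilde\chi_M=\tilde\eta_M\otimes\tilde\xi_M,$$
where $\xi_M$ is an $F$-stable irreducible character of $(G/U)(k_M)$.

After renormalizing, both factors converge. For $y$ of positive degree, let $\omega(y)$ and $\xi(y)$ be the values of $\tilde\eta_M(y)$ and $\tilde\xi_M(y)$ for almost all $M$. Then $a_m(1,y)=\omega(y)\xi(y)$.

Call a function on the elements of positive degree of $\Gamma$ a *virtual character* if it is the restriction of a virtual character of $\Gamma$. The average of a virtual character over the elements of degree $m$ is its trace on the $(G/G^\circ)$-invariants, and so it is a Lefschetz function of $m$. By (1), the proposition of 4.1 follows from the next two lemmas.

### 4.4. The Heisenberg case

**Lemma.** *The function $\omega$ is a virtual character of $\Gamma$.*

*Proof.* Let $\zeta_M$ be the central character of $\eta_M$. For fixed $z\in Z$, the number $\zeta_M(z)$ is a root of unity of bounded order. It therefore has a constant value $\zeta(z)$ for almost all $M$. If $z\in H(k_c)$, then $\zeta_M(z)=\mathcal N_{F^c}(z)^{M/c}$, so $\zeta(z)=1$. Thus $\zeta$ is a character of $J$.

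Let $y$ have degree $m>0$. The space $\mathrm{End}(\eta_M)$ has a basis consisting of the operators $\eta_M(\dot u)$, where $\dot u$ lifts $u\in\bar U(k_M)/J$. Conjugation by $\tilde\eta_M(y)$ permutes the lines which they span. Taking the trace gives
$$|\omega(y)|^2=\frac1{|J|}\sum_{u\in\bar U,\ u^{-1}y(u)\in J}\zeta\bigl(u^{-1}y(u)\bigr).$$
By Lang's theorem, this is $0$ if $\zeta\neq1$, and it is $|\bar U^y|$ if $\zeta=1$. In the first case $\omega=0$ and there is nothing to prove. Assume $\zeta=1$.

Consider the descent $f_y(g)=\tilde\eta_M(gF^M,y)$, for $g\in U^y$. Since $\eta_M$ is irreducible on $U(k_M)$, this function has norm $1$ on $U^y$. By 4.1(1), it equals $\omega(y)\mathcal N_y^{-1}$ on $H^y$. The subgroup $H^y$ already accounts for the whole norm, so $f_y$ vanishes elsewhere. Convolving on $U^y$, we find
$$\langle f_y*f_y,f_y\rangle=q^{m\dim H}\,\omega(y).\tag{1}$$

Choose $c$ such that $\Phi=G(k_c)\rtimes F^{\mathbb Z}$ maps onto $\Gamma$. For $c\mid M$, the extension $\tilde\eta_M$ makes the local system $L_{\eta_M}$ on $UF^M$ equivariant under $\Phi$. Let $m_0\geq1$. By 2.8(2), there are integers $M$, $M'$ and $M+M'$ for which the above description of $f_y$ holds for all $y\in\Phi$ of degree between $1$ and $m_0$.

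The group $\Phi$ acts on the multiplicity space of $L_{\eta_{M+M'}}$ in $L_{\eta_M}*L_{\eta_{M'}}$, the convolution being taken for the group $U$. For these $y$, the alternating trace of $y$ on this space is (1). By 3.2(1), applied to $U$, the space has dimension at most
$$\kappa\,\eta_M(1)\,\eta_{M'}(1)/\eta_{M+M'}(1)\leq\kappa .$$

So, for every $m_0$, the function $q^{m\dim H}\omega$ agrees in degrees $1$ to $m_0$ with the alternating character of a graded representation of dimension at most $\kappa$. Apply 2.1(2) to the sequences $j\mapsto yF^{cj}$, in which $F^c$ is central. It shows that, for $m_0$ large, these characters are all equal. Hence $\omega$ is a virtual character of $\Phi$. Averaging over the finite kernel of $\Phi\to\Gamma$ proves the lemma. □

### 4.5. The reductive case

**Lemma.** *The function $y\mapsto\xi(y)/|R^y|$ is the quotient of a virtual character of $\Gamma$ by a denominator, evaluated at the degree of $y$.*

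*Proof.* We may assume $U=1$, so that $G^\circ=R$. Let $b$ be the limit character of the $\tilde\xi_M$. Fix an $F$-stable Borel subgroup $TV$ of $R$, with $F$-stable maximal torus $T$ and unipotent radical $V$. Let $W$ be the Weyl group.

Let $\Lambda$ be the normalizer of $T$ in $G(k_c)\rtimes F^{\mathbb Z}$, where $c$ is sufficiently divisible. It maps onto $N_{\widetilde G}(T)/T=W\rtimes\Gamma$. Let $l(z)$ denote the length of the $W$-component of $z\in\Lambda$.

For $z\in\Lambda$ of degree $m>0$, choose $y\in\Lambda\cap Rz$ normalizing $V$. Consider the Deligne–Lusztig variety
$$Y_z=\{hV\in R/V:\ h^{-1}yh\in VzV\}.$$
The group $R^y\times T^z$ acts on it by $(g,t)\,hV=ght^{-1}V$. Put
$$\varphi(z)=\frac1{|R^y|}\sum_{g\in R^y}b_m(g,y)\sum_i(-1)^i\operatorname{tr}\bigl(g\mid H_c^i(Y_z)\bigr).$$
This does not depend on $y$. The expression of the regular character in terms of Deligne–Lusztig characters [DL, 7.5] gives
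$$\frac{\xi(y)}{|R^y|}=\frac{q^{-m\dim V}}{|\Lambda\cap R|}\sum_{z\in\Lambda\cap Ry}\frac{(-1)^{l(z)}\varphi(z)}{|T^z|}.\tag{1}$$

We have $|T^z|=\det(z-1)$, the determinant being taken on the rational cocharacter space of $T$. On this space $z^e=q^{em}$ for a fixed $e$. Hence
$$(q^{em}-1)^{\dim T}/|T^z|=\det(1+z+\dots+z^{e-1}),$$
which is a virtual character of $\Lambda$. In view of (1), it suffices to prove:

(2) $\varphi$ is the restriction to positive degrees of a character of $\Lambda$.

Let $X_M$ be the space of $V(k_M)$-invariants in $\xi_M$. Its dimension is at most $d=|G/R|\,|W|$. The characters of $T(k_M)$ occurring in it form an $F$-stable set with at most $d$ elements. They are therefore fixed by $F^{d!}$, and they come from a finite $\Lambda$-stable set $\Theta$ of multiplicative local systems on $T$, independent of $M$. For $\theta\in\Theta$, let $1_\theta$ be the corresponding projector of $X_M$.

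Let $\mathsf h_z$ be the operator on $X_M$ defined by the double coset $V(k_M)zV(k_M)$. The relations of Yokonuma [Y] are
$$\mathsf h_z\mathsf h_{z'}=\mathsf h_{zz'}\quad\text{if }l(zz')=l(z)+l(z'),\qquad \mathsf h_z1_\theta=1_{z\theta}\mathsf h_z,$$
$$\mathsf h_s^2=q^M\mathsf h_{s^2}+(q^M-1)\sum_{\theta\circ\alpha^\vee=1}1_\theta\mathsf h_s ,$$
where $s$ is a standard lift of the reflection in a simple root $\alpha$. For almost all $M$, the group $\Lambda\cap T$ acts trivially on $X_M$. It follows that
$$\mathsf h_{z_1}\cdots\mathsf h_{z_j}=\mathsf h_{z_1\cdots z_j}+(q^M-1)\sum_{\theta,z}P_{\theta,z}(q^M)\,1_\theta\mathsf h_z,\tag{3}$$
where the $P_{\theta,z}$ are polynomials independent of $M$, and $z$ has the degree of $z_1\cdots z_j$.

We now apply Kottwitz's method. Let $z$ have degree $m>0$, and let $t\in T^z$. By Lang's theorem in $T$, the pair $(tF^M,z)$ is conjugate to a pair $(F^M,t'z)$ with $t'\in T(k_M)$. Consider the triples $(x,y',hV)$, taken modulo $R$, in which $x$ and $y'$ commute and
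$$h^{-1}xh\in VtF^M,\qquad h^{-1}y'h\in VzV .$$
We integrate the function $\tilde\xi_M(x,y')$ over these triples in two ways. We may first normalize $y'=y$. Alternatively, we may normalize $h=1$ and then conjugate $x$ to $F^M$ by an element of $TV$. For almost all $M$, this gives
$$\frac1{|R^y|}\sum_{g\in R^y}b_m(g,y)\,\bigl|Y_z^{(g,t)F^M}\bigr|=\operatorname{tr}\bigl(t'\mathsf h_z\mid X_M\bigr).\tag{4}$$

By the Lefschetz formula, the left side is a power sum in $M$. By 4.1(1), the right side equals
$$\sum_{z\theta=\theta}\theta_z(t)^{-1}\operatorname{tr}(1_\theta\mathsf h_z).$$
Fourier inversion on $T^z$ shows that each $\operatorname{tr}(1_\theta\mathsf h_z)$ agrees with a power sum for almost all $M$. For $z\theta\neq\theta$ this trace is zero.

Let $\varepsilon$ denote evaluation of power sums at $M=0$. If a power sum vanishes for almost all $M$, it vanishes on all multiples of some integer, by 2.8(1) and the Skolem–Mahler–Lech theorem. It then vanishes at $0$. So $\varepsilon$ is a well-defined ring homomorphism on power sums taken up to equality for almost all $M$.

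Taking $t=1$ in (4), we get $\varepsilon(\operatorname{tr}\mathsf h_z)=\varphi(z)$. Since $\varepsilon(q^M-1)=0$, equation (3) gives, for elements $z_i$ of positive degree,
$$\varepsilon\bigl(\operatorname{tr}(\mathsf h_{z_1}\cdots\mathsf h_{z_j})\bigr)=\varphi(z_1\cdots z_j).$$

Traces on a space of dimension at most $d$ satisfy the Frobenius identity in $d+1$ variables. Therefore $\varphi$ is central and satisfies the same identity on the semigroup of elements of positive degree. Adjoin a unit, and put $\varphi(1)=d$. We obtain a pseudo-character of a monoid, which is the trace of a complex representation [R].

The element $F^c$ is central. On the summand where it is nilpotent, all the elements of positive degree are nilpotent, and so have trace zero. On the complementary summand the representation extends to $\Lambda$. This proves (2) and the lemma. □

This completes the proof of the proposition of 4.1.

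## 5. Conclusion

### 5.1. Removal of the denominators

**Lemma.** *Let $f=(f_m)$ be a family whose values lie in $\overline{\mathbb Z}[1/d]$. If $Df$ is geometric for some denominator $D$, then $f$ is geometric.*

*Proof.* By induction on the number of factors, we may assume $D(m)=q^{jm}-1$. After stratifying and filtering by weights [De], we can write $Df$ as a signed sum of trace functions of pointwise pure equivariant sheaves. Twist each of these by a power of $q^j$ so that its weight lies in $[0,2j)$. This gives
$$Df=Df'+f'',$$
where $f'$ is geometric and $f''$ involves only weights in $[0,2j)$.

Fix $(g,y)\in P(0,m)$ and put $Q=q^{jm}$. The sequence $i\mapsto(Q^i-1)f_{mi}(g,y^i)$ is a power sum with algebraic values, so its values lie in a number field. The numbers $f_{mi}(g,y^i)$ therefore lie in a finitely generated ring.

The Hadamard quotient theorem [P] states that a quotient of two linear recurrence sequences whose terms lie in a finitely generated ring is a linear recurrence sequence. So $i\mapsto f''_{mi}(g,y^i)$ is the product of $Q^i-1$ with a linear recurrence sequence. If such a product is nonzero, it has two characteristic roots whose absolute values have ratio at least $Q$. But all the roots of our sequence have absolute value in $[1,Q)$. Hence $f''=0$ and $f=f'$. □

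### 5.2. Proof of Theorem 2

By 2.8 and 3.3, it remains to show that a limit character $a$ is geometric. We normalize it as in 2.8(3). Let $\Pi\subset CS(G)$ be its packet. It is finite and $F$-stable.

The function $\delta(g,y)$, equal to $1$ for $g=1$ and to $0$ otherwise, is the unit of $C(0,m)$ for convolution. As $b$ runs over limit characters attached to the elements of $CS(G)^{F^m}$, the $b_m^*$ form an orthonormal basis, and $\langle\delta,b_m^*\rangle=\tau_m(b)$. Using the second assertion of the proposition of 3.4, we obtain
$$a_m=a_m*\delta=\sum_{b\in\Pi^{F^m}}\tau_m(b)\;a_m*b_m^*.\tag{1}$$
Each term is independent of the normalization of $b$.

Consider an $F$-orbit in $\Pi$, of length $c$, and an element $b$ of it. Apply the propositions of 3.4 and 4.1 over $k_c$. They show that the term of $b$ becomes geometric over $k_c$ after multiplication by a denominator. The other terms of the orbit are its transforms under the powers of $F$. By 2.4(3), the sum of these terms becomes geometric over $k$ after multiplication by a denominator.

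There are finitely many orbits. So $Da$ is geometric for some denominator $D$, and $a$ is geometric by 5.1. We choose such a complex for one element in each $F$-orbit of $CS(G)$, working over its field of definition, and transport it by $F$ to the others. This proves Theorem 2. □

### 5.3. The case of a reductive group

We prove Theorem 3. We use Lusztig's theorem that the characteristic functions of the $F^m$-stable character sheaves form an orthonormal basis of $C(0,m)$, for Weil structures normalized compatibly with extension of the base field. This is [L1, 25.2], whose hypothesis on the characteristic is removed by [L3].

Working over $k_m$, we may assume $m=1$. It suffices to show that, for every limit character $a$, the function $a_1$ is proportional to a characteristic function. Let $\Pi$ be the packet of $a$. Since the functions $\tilde\sigma$, for $\sigma\in\mathrm{Irr}_1$, span $C(1,1)\simeq C(0,1)$, one of them has a nonzero convolution with $\tilde\chi_M$. So $\Pi$ contains an element $\sigma\in\mathrm{Irr}_1$. We first show:

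(1) only finitely many character sheaves $\mathcal A$ satisfy $\langle a_m,t_{\mathcal A,m}\rangle\neq0$ for some $m$.

For such an $\mathcal A$, we have $L_{\chi_M}*\mathcal A\neq0$ by 2.3(2). Hence $L_\sigma*\mathcal A\neq0$.

Let $B$ be an $F$-stable Borel subgroup. By its definition and the decomposition theorem, $\mathcal A$ is, up to a shift, a summand of the average over $G/B$ of a complex on $G$ which is equivariant under left translation by $B$ against some Kummer local system $\theta$. Each $\theta$ gives finitely many $\mathcal A$.

Write $\theta_B$ for the sheaf $\theta$ on $B$, extended by zero. Then $L_\sigma*\theta_B\neq0$. By the equivariance of $L_\sigma$, this complex is isomorphic to $\theta_B*L_\sigma$. It is therefore $(B,\theta)$-equivariant on both sides. Being nonzero on some cell $B\dot wFB$, it forces $\theta$ to be fixed by $wF$. There are finitely many such $\theta$, and (1) follows.

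Write $a_m=\sum_{\mathcal A}c_{\mathcal A}(m)\,t_{\mathcal A,m}$. By (1), this is a finite sum independent of $m$, in which only the sheaves fixed by $F^m$ contribute. By the Lefschetz formula, $|G(k_m)|\,c_{\mathcal A}(m)$ is a Lefschetz function over the field of definition of $\mathcal A$.

Now $a$ is geometric, and trace functions determine classes in the Grothendieck group. Compare the coefficients of the simple perverse sheaf $\mathcal A$ in the family $|G(k_m)|\,a_m$. This shows that $c_{\mathcal A}$ itself is a Lefschetz function. Moreover
$$\sum_{F^m\mathcal A\simeq\mathcal A}|c_{\mathcal A}(m)|^2=1\qquad\text{for all }m.\tag{2}$$

Let $r$ be the largest, or the smallest, absolute value of a number $\alpha$ such that $\alpha^m$ occurs in some $c_{\mathcal A}$. The coefficient of $r^{2m}$ on the left side of (2) is the sum of the squares of the integer coefficients of the terms with $|\alpha|=r$, taken over representatives of the $F$-orbits. It is positive. So $r=1$ in both cases, and the sum of the squares is $1$.

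Only one orbit therefore occurs, with a single term. Since $a_1\neq0$, this orbit is a fixed point $\mathcal A$. We conclude that $a_m=\pm u^m\,t_{\mathcal A,m}$ for all $m$, with $|u|=1$. This proves Theorem 3. □
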